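\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bbR{\mathbb R}
\newcommand\bbB{\mathbb B}
\newcommand\bbK{\mathbb K}
\newcommand\bbH{\mathbb H}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\sX{\mathscr X}
\newcommand\sZ{\mathscr Z}
\newcommand\ori{\mathfrak o}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}
\newcommand\norm[1]{\lVert #1\rVert}

\begin{document}
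\title{Hodge theory on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hodge Laplacian of any compact Alexandrov space with curvature bounded below has compact resolvent, and that its kernel is isomorphic to intersection cohomology. This was known under a bi-Lipschitz hypothesis on the local structure of the space. Our estimates are uniform on noncollapsed families. They establish Lott's conjecture that the first positive eigenvalue on the $p$-forms of a closed manifold is bounded below in terms of the dimension, diameter, volume and a lower bound for the sectional curvature. We also show that the $L^2$ Stokes theorem holds on an orientable Alexandrov space exactly when it is a Witt space. The proof treats ideal boundary conditions one stratum at a time and builds a parametrix from a pair of dual mezzoperversities.
\end{abstract}

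\maketitle
\tableofcontents

\section*{Introduction}

This paper is concerned with de Rham and Hodge theory on singular spaces whose geometry is specified by a curvature inequality rather than by a local model.

Such spaces turn up in problems about smooth manifolds. A Gromov--Hausdorff limit of $n$-manifolds with sectional curvature at least $-1$ is an Alexandrov space, and so are convex hypersurfaces and quotients of closed manifolds by compact groups of isometries. Perelman \cite{Perelman} showed that every point of an Alexandrov space has a neighborhood homeomorphic to a cone, so that these spaces are stratified by topological manifolds. His homeomorphisms, however, come with no control on derivatives, and the points where the metric is singular may be dense.

A compact $n$-dimensional Alexandrov space $X$ contains an open set $X^*$ of full measure which is a Lipschitz Riemannian manifold. The exterior derivative on $X^*$ has a maximal domain
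\[
\cD_{\max}(d)=\{u\in L^2: du\in L^2\},
\]
and a minimal domain $\cD_{\min}(d)$, the graph closure of the elements with compact support in $X^*$. Lott \cite{Lott18} introduced the Laplacian $\Delta=dd^*+d^*d$ of the maximal extension. Extending Cheeger's theory of conic metrics \cite{Cheeger}, he proved that $\Delta$ has compact resolvent and computes intersection homology, provided $X$ is locally bi-Lipschitz to iterated cones. This hypothesis is expected always to hold but, to our knowledge, no proof is available. Our first result removes it. The space may have boundary and need not be orientable.

\begin{main}\label{thm:Hodge}
On any compact Alexandrov space $X$ the operator $\Delta$ has compact resolvent. There is a strong Kodaira decomposition, and
\[
\ker\Delta_p\;\cong\;H^p(\cD_{\max}(d),d)\;\cong\;IH^p_{\bar n}(X),
\]
where the last group is the cohomology of Deligne's sheaf for the upper middle perversity.
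\end{main}

The estimates behind this theorem do not depend on the individual space, and they are new for smooth manifolds as well. Colbois and Courtois \cite{CC} bounded the first positive eigenvalue on $p$-forms from below in terms of diameter, volume and a two-sided bound on sectional curvature. Lott \cite{Lott04} conjectured that the upper curvature bound can be dropped. This would follow from a bi-Lipschitz form of Perelman's stability theorem, for which no proof has been published (see \cite{Kapovitch}). In a related direction, Honda and Mondino \cite{HM} treat one-forms on four-manifolds with bounded Ricci curvature. We prove the conjecture, for all eigenvalues and for singular spaces.

\begin{main}\label{thm:Gap}
Given $n$, $D$ and $v>0$, there is a $c>0$ with the following property. If $X$ is an $n$-dimensional Alexandrov space with curvature at least $-1$, diameter at most $D$ and volume at least $v$, then the $j$-th positive eigenvalue of $\Delta$ on $p$-forms satisfies
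\[
\lambda_{j,p}(X)\ge c\,j^{2/n}\qquad\text{for all } j\ge1 \text{ and } 0\le p\le n.
\]
In particular this holds for closed Riemannian manifolds with $\sec\ge-1$ and these bounds on diameter and volume.
\end{main}

Our strategy comes from the work of Albin, Leichtnam, Mazzeo and Piazza \cite{ALMP} on iterated edge metrics. They proceed through the strata in order of depth. Once the analysis on the earlier strata is done, the cohomology of the links forms a flat bundle over the next one. A boundary condition there is a flat subbundle of the middle degree part, and a system of such choices is called a \emph{mezzoperversity}. Each mezzoperversity has a dual, with which it is paired by integration. We use the two extreme mezzoperversities, which are dual to each other and correspond to $\cD_{\max}$ and $\cD_{\min}$. They can differ, as they do on the spherical suspension of $\mathbb{CP}^2$, and our proof for either one needs the other.

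Two difficulties arise in carrying this out. The first is that we have no model metric near a stratum, and hence no asymptotic expansions. As a substitute we construct forms that represent the link classes allowed by the boundary condition and grow no faster than they would on an exact edge. This requires that the norm of a link class stay bounded through infinitely many scales, which we deduce from triangle comparison.

The second is that we have no normal operator to invert. Instead we represent the cohomology class of the diagonal in $X\times X$, at each scale $r$, by a kernel made of such forms, with one mezzoperversity in the first variable and its dual in the second. For topological reasons the kernels at scales $r$ and $r/2$ are homotopic, and the homotopy has operator norm $O(r)$. The sum of these homotopies is the parametrix. Only the topological form of the stability theorem is used.

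Several other ideas are borrowed. That quantitative local topology and volume growth suffice to produce reproducing kernels is due to Semmes \cite{Semmes}, who obtained Sobolev and Poincar\'e inequalities on metric manifolds in this way. On the top stratum our parametrix is a cochain version of his construction. Counting the scales at which the geometry changes is a standard device in quantitative stratification, see \cite{LN}. We also use Weil's double complex \cite{Weil}, and the averaged homotopy in \S\ref{sec:PL} is modeled on an argument of Mineyev \cite{Mineyev}.

Finally, the parametrix tells us when no boundary condition is needed.

\begin{main}\label{thm:Stokes}
Let $X$ be a compact Alexandrov space whose top stratum is orientable. Then $\cD_{\min}(d)=\cD_{\max}(d)$ if and only if $X$ is a Witt space. In that case the Hodge star induces Poincar\'e duality on $\ker\Delta$.
\end{main}

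We do not treat the intermediate mezzoperversities here.

\section{Strata and boundary conditions}

\subsection{Alexandrov spaces}
Fix $n\ge2$ (the case $n=1$ is elementary) and $v>0$. Let $\sX$ be the class of complete $n$-dimensional Alexandrov spaces of curvature at least $-1$ in which every ball of radius $r\le1$ has volume at least $vr^n$. By the Bishop--Gromov inequality, the spaces in Theorem \ref{thm:Gap} lie in one such class. If $X\in\sX$ and $r\le1$, then the rescaled space $r^{-1}X$ is in $\sX$. Constants depend only on $n$, $v$ and the parameters named. We write $F^\eps$ for the open $\eps$-neighborhood of a set $F$.

We use the following known results.

\begin{itemize}
\item[(A1)] \cite{BGP,OS,Petrunin} The pointed members of $\sX$ form a compact metrizable space in the Gromov--Hausdorff topology, and their balls of radius $r\le1$ have volume at most $Cr^n$. For a fixed small $\delta$, the set $X^*$ of $(n,\delta)$-strained points is an open Lipschitz manifold of full measure. It carries a measurable Riemannian metric which is locally comparable to the Euclidean one, induces Hausdorff measure, and satisfies $|df|\le\operatorname{Lip}f$. The points with tangent cone $\bbR^n$ form a dense convex subset of $X^*$. Hence $O\cap X^*$ is connected whenever $O$ is open and connected.

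\item[(A2)] \cite{Perelman,Kapovitch} Each point has a neighborhood pointed homeomorphic to its tangent cone. If $(X_m,x_m)\to(Z,z)$ in $\sX$, with Gromov--Hausdorff approximations $f_m:Z\to X_m$, then there are $R_m\to\infty$ and open embeddings $\theta_m:B(z,R_m)\to X_m$ with $d(\theta_m,f_m)\to0$ uniformly on bounded sets.

\item[(A3)] \cite{Siebenmann}, see also \cite[\S4]{Kapovitch}. Let $T\subset O\subset Z$, with $T$ compact and $O$ open. An open embedding $O\to Z$ sufficiently close to the inclusion is isotopic, through open embeddings, to one which equals the inclusion on $T$.

\item[(A4)] \cite{LN} For each $\eps>0$ there is a $C$ with the following property. Let $T\subset B(x,1)$, and suppose that no ball $B(y,s)$ with $y\in T$, $s\le1$, is $\eps s$-close to a ball in a metric product $\bbR^{k+1}\times Y$. Then every $r$-separated subset of $T$, $r\le1$, has at most $Cr^{-k}$ points.
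\end{itemize}

We call the $\theta_m$ \textbf{stability maps}. They are open and almost isometric, and balls are connected, so for every $R$ their images eventually contain $B(x_m,R)$.

A space is multiconical of dimension $j$ if each point has a neighborhood pointed homeomorphic to the open cone $C(L)$ on a compact multiconical space of dimension $j-1$. The empty set has dimension $-1$, and its cone is a point. Assign to $x\in X$ the largest $k$ for which $x$ has a neighborhood pointed homeomorphic to $\bbR^k\times C(L)$ with $L$ compact and multiconical. Let $\Sigma_k=\Sigma_k(X)$ be the closed set where this number is at most $k$, and put
\[
X[k]=X\setminus\Sigma_{k-1},\qquad S=\Sigma_k\setminus\Sigma_{k-1}.
\]
Thus $X[n]$ is the set of manifold points, $X[0]=X$, and the \textbf{stratum} $S$ is a $k$-manifold. A \textbf{chart} along $S$ is an open set $U\cong\bbR^k\times C(L)$ with $U\cap S=\bbR^k\times\{\text{vertex}\}$. A \textbf{shell} in $U$ is a compact subset of the form $(\text{closed ball})\times[a,b]\times L$ with $0<a<b$. Open embeddings preserve all of this structure.

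\begin{lemma}\label{lem:Packing}
An $r$-separated subset of $\Sigma_k\cap B(x,1)$, $r\le 1$, has at most $Cr^{-k}$ points. An $r$-separated subset of a fixed compact set $T\subset X[n]\setminus X^*$ has $O(r^{2-n})$ points.
\end{lemma}

\begin{proof}
We check the hypothesis of (A4). If it failed on $\Sigma_k$ for every $\eps$, a sequence of rescalings based at points of $\Sigma_k$ would converge to some $(Z,z)$ whose tangent cone at $z$ splits off $\bbR^{k+1}$. Then $z\notin\Sigma_k(Z)$. But the stability maps show that $z$ is a limit of points of this closed set.

For the second claim, rescale so that $\dist(T,\Sigma_{n-1})>2$ and argue in the same way with $k=n-2$. Now $z$ is a manifold point whose tangent cone splits off $\bbR^{n-1}$, so this cone is $\bbR^n$. The base points are then eventually strained, contrary to the choice of $T$.
\end{proof}

\subsection{The two extreme mezzoperversities}
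Let $\ori$ be the orientation line bundle of $X[n]$. For $O\subset X$ open, let $\cL_{\max}(O)$ be the space of real forms $u$ on $O\cap X^*$ such that $u$ and $du$ are square integrable near every point of $O$. From now on the minimal domain consists of $\ori$-valued forms. Let $\cL_{\min}(O)$ be the space of $\ori$-valued forms $u$ such that $\chi u\in\cD_{\min}(d)$ for every Lipschitz $\chi$ with compact support in $O$.

Both are complexes of soft sheaves, and both are preserved by multiplication by the \textbf{Lipschitz forms} $f_0\,df_1\wedge\dots\wedge df_j$. By the calculus on Lipschitz manifolds \cite{Teleman},
\begin{equation}\label{eq:Stokes}
\int d(u\wedge u')=0\qquad\text{if $u\in\cL_{\max}$, $u'\in\cL_{\min}$, and one of them has compact support,}
\end{equation}
and the Hodge star carries $\cD_{\min}(d)$ onto the domain of the adjoint of the maximal extension.

\begin{lemma}\label{lem:Cutoff}
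Let $\rho$ be the distance to a closed set $T\subset X\setminus X^*$. Suppose $u$ has compact support, lies in $\cL_{\min}$ off $T$, and $u,du\in L^2$. If $\int_{r\le\rho\le2r}|u|^2=O(r^2)$, then $u\in\cD_{\min}(d)$.
\end{lemma}

\begin{proof}
Let $\chi_J$ rise linearly in $\log\rho$ from $0$ at $\rho=2^{-2J}$ to $1$ at $\rho=2^{-J}$. Then $\norm{d\chi_J\wedge u}^2=O(1/J)$, so $\chi_Ju\to u$ in the graph norm.
\end{proof}

Together with Lemma \ref{lem:Packing}, this shows that parallel sections of $\ori$ over open subsets of $X[n]$ belong to $\cL_{\min}$ (compare \cite{KMS}). In particular neither domain depends on the $\delta$ used to define $X^*$.

The corresponding topological objects are Deligne's sheaves \cite{GM}. Set
\[
\bar p_{\max}(\ell)=\lfloor(\ell-1)/2\rfloor,\qquad \bar p_{\min}(\ell)=\lfloor(\ell-2)/2\rfloor,\qquad E_{\max}=\bbR,\qquad E_{\min}=\ori .
\]
We drop the subscript when a statement applies to both cases. Let $\cP=E$ on $X[n]$. To extend $\cP$ across $j:X[k+1]\to X[k]$, apply $Rj_*$ and truncate along $S$ above degree $\bar p=\bar p(n-k)$. By definition, $IH^*_{\bar n}(X)=\bbH^*(X;\cP_{\max})$.

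For any real vector space $B$, the complex $\cF=\cP\otimes B$ is characterized by its restriction $E\otimes B$ to $X[n]$ and by the conditions, at each point $x$ of each stratum $S$,
\begin{equation}\label{eq:Axioms}
\cH^p(\cF)_x=0\ \text{ for }p>\bar p,\qquad \cH^p(\cF)_x\xrightarrow{\ \cong\ }(R^pj_*j^*\cF)_x\ \text{ for }p\le\bar p .
\end{equation}
By adjunction, a morphism $\cP\otimes B\to\cP\otimes B'$ is determined by its restriction to $X[n]$. The construction commutes with open embeddings and with products with an interval. Hence isotopic open embeddings induce the same map on cohomology.

In a chart, the filtration of $U\setminus S\cong\bbR^{k+1}\times L$ is translation invariant, so $\cP$ is pulled back from $L$. Therefore the \textbf{link cohomology}
\[
V=\bbH^*(U\setminus S;\cP)
\]
restricts isomorphically to every shell in $U$, and to the stalk of $Rj_*j^*\cP$ at every point of $U\cap S$. We shall use Wilder's finiteness principle \cite[II.17]{Bredon}, \cite[V.3]{Borel}: if every point has a basis of neighborhoods with finite dimensional cohomology, then restriction from a pair of open sets to a relatively compact pair has finite rank. By induction over the strata, this shows that $V$ is finite dimensional.

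When $\ell=n-k$ is odd, the spaces $V^{(\ell-1)/2}$ form the flat bundle over $S$ considered in \cite{ALMP}. The sheaf $\cP_{\max}$ retains all of it and $\cP_{\min}$ none of it. We say that $X$ is \textbf{Witt} if these bundles vanish for every stratum.

\subsection{The inductive statement}
It is convenient to encode uniform estimates in a sheaf. Fix a nonprincipal ultrafilter on $\mathbb N$, to which the words `almost all $m$' will refer. Let $\bbK$ be the field of real sequences modulo equality for almost all $m$, and $\bbB\subset\bbK$ the valuation ring of bounded sequences.

Let $X_m\to Z$ be a pointed convergent sequence in $\sX$, with stability maps $\theta_m$. Let $\cA$ be the sheaf on $Z$ associated to
\[
O\longmapsto\{(u_m):\ u_m\in\cL(\theta_mO),\ \ \norm{u_m}+\norm{du_m}\text{ bounded}\},
\]
again modulo equality for almost all $m$. This is a complex of $\bbB$-modules. A section over a compact set is represented by a single sequence on a neighborhood of that set, and Lipschitz cutoffs show that $\cA$ is soft.

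\begin{theorem}\label{thm:Local}
For $0\le k\le n$, every such sequence and every ultrafilter, $\cA\cong\cP\otimes\bbB$ over $Z[k]$. That is, $\cA$ resolves $E\otimes\bbB$ over $Z[n]$ and satisfies \eqref{eq:Axioms} on the other strata in $Z[k]$.
\end{theorem}

We prove this by descending induction on $k$, for both boundary conditions at once. The inductive hypothesis is used in the following form.

\begin{lemma}\label{lem:Uniform}
Suppose Theorem \ref{thm:Local} holds for $k$. Then $\cL\cong\cP$ over $X[k]$ for every $X\in\sX$. Moreover, let $T\subset Z[k]$ be compact. Consider sequences of closed forms $\alpha_m$ of bounded norm on $\theta_mO$, for some neighborhood $O$ of $T$, and their classes $[\alpha_m]\in\bbH^*(T;\cP)$. The following hold for almost all $m$.
\begin{itemize}
\item[i)] Every class is represented by such a sequence.
\item[ii)] The classes $[\alpha_m]$ lie in a bounded subset of a finite dimensional subspace.
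\item[iii)] If they vanish, then $\alpha_m=d\beta_m$ on $\theta_mO'$, for some neighborhood $O'$ of $T$, with $\norm{\beta_m}$ bounded.
\end{itemize}
\end{lemma}

\begin{proof}
For a constant sequence of spaces, weak limits along the ultrafilter give a left inverse to $\cL\to\cA$. The conditions \eqref{eq:Axioms} pass to retracts, which proves the first claim.

In general let $I$ be an injective resolution of $\cP$ on $Z[k]$, and let $\cT$ be the soft sheaf associated to the ultrapowers of the complexes $I(O)$. Since charts have finite dimensional cohomology, $I\otimes\bbK\to\cT$ is a quasi-isomorphism. The quasi-isomorphisms $\theta_m^*\cL\to I$ give a map $\cA\to\cT$. The resulting morphism $\cP\otimes\bbB\to\cP\otimes\bbK$ is the inclusion over $Z[n]$, hence everywhere. So the isomorphism $H^*(\cA(T))\cong\bbH^*(T;\cP)\otimes\bbB$ sends $(\alpha_m)$ to $([\alpha_m])$, and i)--iii) follow.
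\end{proof}

\section{The model complexes}

In this section and the next we fix $k$ and, if $k<n$, assume Theorem \ref{thm:Local} for $k+1$. We write $\rho=\dist(\cdot,\Sigma_k)$ and $\bar p=\bar p(n-k)$.

\subsection{Controlled forms}
On an exact edge, a harmonic $p$-form of the link has pointwise size $\rho^{-p}$. The following definition retains this much of the asymptotics.

\begin{definition}
Let $O\subset X[k]$ be open and $u\in\cL(O)$. If $k=n$, we say that $u$ is \textbf{controlled}, of \textbf{complexity} at most $N$, if it is a parallel section of $E$ with $|u|\le N$. If $k<n$, we require instead that
\begin{itemize}
\item[a)] $\norm u+\norm{du}\le N$;
\item[b)] on $O\cap\{\rho<1/N\}$, neither $u$ nor $du$ has a component of degree greater than $\bar p$;
\item[c)] whenever $0<\rho(x)<1/N$, the norms of $u$ and $du$ on $O\cap B(x,\rho(x)/2)$ are at most $N\rho(x)^{n/2-\bar p}$.
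\end{itemize}
\end{definition}

By Lemma \ref{lem:Packing}, condition c) gives, on any unit ball,
\begin{equation}\label{eq:Shell}
\int_{r\le\rho\le2r}|u|^2+|du|^2\le CN^2r^{\,n-k-2\bar p}.
\end{equation}
The exponent is at least $1$ for $\bar p_{\max}$ and at least $2$ for $\bar p_{\min}$. So a section of $\cL$ over $O\setminus S$ satisfying c) is square integrable near $S$ and, by Lemma \ref{lem:Cutoff}, is a section of $\cL$ over $O$.

Given a convergent sequence, let $\cC\subset\cA$ be the subcomplex of germs of sequences of bounded complexity. The aim of this section is the following result.

\begin{proposition}\label{prop:Model}
Over $Z[k]$ we have $\cC\cong\cP\otimes\bbB$.
\end{proposition}

For $k=n$ this is clear. Assume from now until the end of the section that $k<n$. Then $\cC=\cA$ off $S$, and we must verify \eqref{eq:Axioms} along $S$.

\subsection{Link cohomology across scales}
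For $y\in S$ put
\[
W(y,r,A)=\{x:\ d(x,y)<Ar,\ \rho(x)>r/A\}.
\]
Norms on this set are computed in $r^{-1}X$ and denoted $\norm\cdot_r$. We say that $(y,r)$ is \textbf{$\Lambda$-deep} in a chart $U$ if $\Lambda r\le1$ and $B(y,\Lambda r)\subset U$. As before, $V$ is the link cohomology of $U$.

Let $\sZ$ consist of the pointed spaces $(Z,z)$ such that every rescaling of $Z$ is in $\sX$, $\Sigma_{k-1}(Z)=\emptyset$, and $z\in\Sigma_k(Z)$. By stability $\sZ$ is compact, and it contains every limit of spaces $(r_m^{-1}X_m,y_m)$ whose depth tends to infinity.

Let $(Z,z)\in\sZ$. Transporting a chart from a limit of $R^{-1}Z$, $R\to\infty$, we see that every bounded subset of $Z$ lies in a bounded chart. Hence every compact subset of $Z\setminus S$ lies in a shell, and $V_Z=\bbH^*(Z\setminus S;\cP)$ restricts isomorphically to every shell. By compactness and stability there is an $A_0$ such that $W(z,1,A_0-1)$ contains a shell for all $(Z,z)\in\sZ$. For $\xi\in V$ define
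\[
|\xi|_{y,r}=\inf\{\norm\alpha_r:\ \alpha\in\cL(W(y,r,A_0))\text{ is closed and represents }\xi\}.
\]
Suppose the depth tends to infinity and $(r_m^{-1}X_m,y_m)\to(Z,z)$, with any choice of stability maps. These identify the link cohomologies with $V_Z$, and Lemma \ref{lem:Uniform} i), ii) give
\begin{equation}\label{eq:Compare}
|\xi|_{y_m,r_m}\asymp|\theta_m^*\xi|
\end{equation}
for any fixed norm on $V_Z$. Since the ultrafilter is arbitrary, this holds uniformly for large $m$.

\begin{lemma}\label{lem:Whitney}
For every $A\ge A_0$ there are $A',\Lambda,C$ such that, if $(y,r)$ is $\Lambda$-deep, then $|\cdot|_{y,r}$ is a norm and the following hold.
\begin{itemize}
\item[i)] Every $\xi\in V$ has a representative $\alpha$ on $W(y,r,A)$ with $\norm\alpha_r\le C|\xi|_{y,r}$.
\item[ii)] Every closed $L^2$ section $\alpha$ of $\cL$ on $W(y,r,A')$ represents a unique $\xi\in V$ on $W(y,r,A)$, and $|\xi|_{y,r}\le C\norm\alpha_r$. If $\xi=0$, then $\alpha=d\beta$ on $W(y,r,A)$ with $\norm\beta_r\le C\norm\alpha_r$.
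\end{itemize}
\end{lemma}

\begin{proof}
Otherwise take normalized counterexamples with $A'=C=m$ and $\Lambda=m^2$, and pass to a limit $(Z,z)\in\sZ$. Choose a shell $T\supset W(z,1,A+1)$. For large $m$,
\[
W(y_m,r_m,A)\subset\theta_mT\subset W(y_m,r_m,A''),
\]
with $A''$ fixed. Lemma \ref{lem:Uniform} for $T$ and \eqref{eq:Compare} now give a contradiction.
\end{proof}

By i), the norms at comparable scales and nearby points are comparable. Iterating this would lose a power of the ratio of scales, and in even codimension we can afford no loss in \eqref{eq:Shell}. The next lemma is where the curvature bound is used directly.

\begin{lemma}\label{lem:Distortion}
There are $\Lambda$ and $C$ such that, if $(y,r')$ is $\Lambda$-deep and $r=2^{-j}r'$ with $j\ge0$, then
\[
C^{-1}|\xi|_{y,r'}\le|\xi|_{y,r}\le C|\xi|_{y,r'}.
\]
\end{lemma}

\begin{proof}
It is enough to prove this when $(r^{-1}X,y)$ and $(r'^{-1}X,y)$ are $\eps$-close, for some $\eps>0$ of our choosing. Indeed, cover the compact space of pointed members of $\sX$ by $J$ sets of diameter less than $\eps$. Starting from $r'$, pass to the smallest dyadic scale in $[r,r']$ whose rescaling lies in the same set, halve that scale, and repeat. No set is visited twice, so we reach $r$ within $J$ rounds.

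If no $\eps$ works, we obtain a sequence of counterexamples with depth tending to infinity, in which both rescalings converge to the same $(Z,z)\in\sZ$ and the two norms are not uniformly comparable. By Lemma \ref{lem:Whitney}, $r'_m/r_m\to\infty$. Let $f_m:Z\to r_m'^{-1}X_m$ be Gromov--Hausdorff approximations.

For $x\in X_m$ choose a shortest path from $y_m$ to $x$, and let $c_t(x)$ be the point at fraction $t$ along it. Shortest paths do not branch, so $c_tc_{t'}=c_{tt'}$. Since $r_m'\to0$, triangle comparison gives, on $B(y_m,Rr_m')$ for any fixed $R$,
\[
d(c_tx,c_tx')\ge(1-o(1))\,t\,d(x,x'),\qquad 0<t\le1.
\]

Let $s_m\in[r_m,r_m']$ be arbitrary and let $(Y,y)$ be a limit of $(s_m^{-1}X_m,y_m)$. Pointwise limits of $c_{s_m/r_m'}$ and $c_{r_m/s_m}$ along the ultrafilter are maps $Z\to Y$ and $Y\to Z$. They do not decrease distances, and they preserve the distance to the base point. A noncontracting self-map of a compact metric space is a surjective isometry. Applying this to both compositions on closed balls, we find that both maps are surjective isometries. The convergence is locally uniform. For if $x_m\to x$ in $Z$ and the images of $x_m$ tend to the image of $x'$, then noncontraction forces $d(x,x')=0$.

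As $s_m$ was arbitrary, the maps
\[
c_{s/r_m'}\circ f_m:Z\to s^{-1}X_m
\]
are Gromov--Hausdorff approximations with errors tending to zero uniformly in $s\in[r_m,r_m']$. By (A2) there are stability maps $\theta_{m,s}$ uniformly close to them.

Taking $s_m=r_m'/2$ shows that $(Z,z)$ is isometric to $(2Z,z)$. So $Z$ is isometric to its tangent cone at $z$. Its dilations $\delta_t$ act trivially on $V_Z$, and $\delta_{1/2}x$ is the only midpoint of $z$ and $x$. Consequently
\[
\theta_{m,s}^{-1}\circ\theta_{m,s/2}\circ\delta_2\longrightarrow\operatorname{Id}
\]
on bounded sets, uniformly for $s\in[2r_m,r_m']$. By (A3) and isotopy invariance, $\theta_{m,s}^*=\theta_{m,s/2}^*$ on link cohomology, for all large $m$ and all such $s$. Hence $\theta_{m,r_m}^*=\theta_{m,r_m'}^*$. Now \eqref{eq:Compare}, applied at both ends, shows that the two norms are uniformly comparable, a contradiction.
\end{proof}

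\subsection{Local Poincar\'e lemma}\label{sec:PL}
We first recall how cochains are turned into forms. Let $(\varphi_a)$ be a locally finite Lipschitz partition of unity. Let $c$ assign to each tuple $(a_0,\dots,a_i)$ whose supports meet a form defined near their intersection. Put $D=\delta+(-1)^id$, with $\delta$ the \v Cech differential, and
\begin{equation}\label{eq:Real}
\cR_\varphi c=\sum_i\sum_{a_0,\dots,a_i}\varphi_{a_0}\,d\varphi_{a_1}\wedge\dots\wedge d\varphi_{a_i}\wedge c(a_0,\dots,a_i).
\end{equation}
Since $\sum\varphi_a=1$, we have $d\cR_\varphi=\cR_\varphi D$, and $\cR_\varphi$ sends the constant $0$-cochain $\alpha$ to $\alpha$.

Suppose $(\psi_b)$ is a second partition and $c$ is a cocycle defined also on mixed tuples. Then $\cR_\varphi c$ and $\cR_\psi c$ are the images under $\cR_{\varphi\psi}$ of the two pull-backs of $c$ to pairs $(a,b)$. If $h$ is the prism operator between these pull-backs, then
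\begin{equation}\label{eq:Prism}
\cR_\psi c-\cR_\varphi c=d\,\cR_{\varphi\psi}(hc).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:Model}]
Let $z\in S\subset Z$ and let $U$ be a small chart about $z$. By b), $\cC_z$ vanishes above degree $\bar p$. For $p\le\bar p$ we must show that $\cH^p(\cC)_z\to V^p\otimes\bbB$ is bijective. We work in $X=X_m$ near $x=\theta_m(z)$, with constants independent of $m$.

\emph{A double complex.} For $s=2^{-j}\eps$, $j\ge0$, choose a maximal $s$-separated set $Y_s\subset S\cap B(x,\eps)$ containing $x$. Thus $Y_\eps=\{x\}$. A \emph{vertex} is a pair $a=(y,s)$ with $y\in Y_s$. On $B(x,\eps/4)\setminus S$ there is a partition of unity $(\varphi_a)$ of bounded overlap, with $\varphi_a$ supported in $W(a,4)$ and $|d\varphi_a|\le C/s$.

Call $(y,s)$ and $(y',s')$ $A$-close if $A^{-1}\le s/s'\le A$ and $d(y,y')\le A\max(s,s')$. A cochain of \emph{level} $A$ assigns, in an alternating way, a section of $\cL$ over $\bigcup_jW(a_j,A)$ to each tuple of pairwise $A$-close vertices. It has \emph{growth} $\gamma\ge0$ if, for tuples at scale $s$, this section and its differential have $\norm\cdot_s$-norm $O(s^{-\gamma})$. We use the same terms for $V$-valued cochains, with the norm $|\cdot|_{x,\eps}$.

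Each operation below produces a cochain of any prescribed level from one of sufficiently high level, and we perform only finitely many of them. We fix these levels first. Then we take $\eps$ so small that all vertices are deep enough in $\theta_mU$. By Lemmas \ref{lem:Whitney} and \ref{lem:Distortion}, all the norms $|\cdot|_a$ are then uniformly equivalent.

\emph{Cochains with values in $V$.} We claim that a $V$-valued $i$-cocycle $\xi$ of growth $\gamma$ is the coboundary of a cochain of growth $\gamma$, provided that
\begin{equation}\label{eq:Range}
i\ge1\text{ and }\gamma>0,\qquad\text{or}\qquad i\ge2\text{ and }\gamma=0 .
\end{equation}
On $S\cap B(x,\eps)$ take a partition of unity subordinate to the balls of radius $2s$ about $Y_s$, with Lipschitz constants $O(1/s)$. For a vertex $a=(y,r)$ and $s>r$, its values at $y$ define a probability measure $\mu_sa$ on the vertices of scale $s$. For $s\le r$ let $\mu_sa$ be the point mass at $a$. Extend $\xi$ multilinearly and put
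\[
h\xi(a_0,\dots,a_{i-1})=\sum_{s<\eps}\ \sum_{j=0}^{i-1}(-1)^j\,\xi(\mu_sa_0,\dots,\mu_sa_j,\mu_{2s}a_j,\dots,\mu_{2s}a_{i-1}).
\]
For a tuple at scale $r$, the terms with $s\ll r$ vanish because $\xi$ is alternating. Since $\mu_\eps$ is constant, the prism identities sum to $\xi=-\delta h\xi$.

If $\gamma>0$, the terms are $O(s^{-\gamma})$ and their sum is $O(r^{-\gamma})$. Suppose $\gamma=0$ and $i\ge2$. For $s\gg r$, replacing every $a_j$ by $a_0$ changes a term by $O(r/s)$. After this replacement there are at least three arguments, taking at most two values, so the term vanishes. Hence $h\xi$ is bounded. Antisymmetrizing $h\xi$ proves the claim.

\emph{Reduction of cocycles.} Let $c$ be a $D$-cocycle of growth $\gamma$, and let $c^i$ be its component of lowest \v Cech degree. The values of $c^i$ are closed. By Lemma \ref{lem:Whitney} ii), their classes form a $V$-valued $i$-cocycle $\xi$ of growth $\gamma$.

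If \eqref{eq:Range} holds, write $\xi=\delta\xi'$, represent $\xi'$ by Lemma \ref{lem:Whitney} i), and subtract $D$ of the resulting cochain, which has \v Cech degree $i-1$. This makes $\xi=0$. Once $\xi=0$, the primitives from Lemma \ref{lem:Whitney} ii) form a cochain of \v Cech degree $i$, and subtracting $\pm D$ of it removes $c^i$. Both steps preserve the growth, and the process ends when the form degree becomes negative.

\emph{Injectivity.} Let $\alpha$ be a closed controlled $p$-form on $\theta_mU$ whose class in $V$ is zero. As a constant $0$-cochain it has growth $\bar p-p$, hence also growth $\gamma=\bar p-p+1>0$. At $i=0$ we have $\xi=0$, and afterwards \eqref{eq:Range} holds. So $\alpha=Db$ with $b$ of total degree $p-1$ and growth $\gamma$. Then $\beta=\cR_\varphi b$ satisfies $d\beta=\alpha$, and its mean size on $B(x',\rho(x')/2)$ is $O(\rho^{-(p-1)-\gamma})=O(\rho^{-\bar p})$. By \eqref{eq:Shell} and the remark following it, $\beta$ is controlled with bounded complexity.

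\emph{Surjectivity.} Let $\xi\in V^p$. By Lemma \ref{lem:Uniform} i), $|\xi|_{x,\eps}$ is bounded in $m$. Lemma \ref{lem:Whitney} i) gives a $0$-cochain $b$ of representatives of $\xi$, of growth $0$. The cocycle $Db=\delta b$ has \v Cech degree one and its classes vanish. The reduction therefore uses the claim only for $i\ge2$, and gives $Db=Db'$ with $b'$ of growth $0$ and of \v Cech degrees at least one.

The $p$-form $\cR_\varphi(b-b')$ is closed and has mean size $O(\rho^{-p})$, so it is controlled with bounded complexity. To find its class, take $a=(x,s)$ with $s$ small and apply \eqref{eq:Prism} on $W(a,A_0)$, with $\psi$ the trivial partition indexed by $a$. This shows that the form is cohomologous there to $b(a)$. Its class is therefore $\xi$.
\end{proof}

\section{Parametrix construction}

Proposition \ref{prop:Model} concerns only controlled forms. We now construct a bounded homotopy that carries an arbitrary closed $L^2$ form to a controlled one. The case $k=n$ is again included.

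\subsection{Cohomology along the diagonal}
For $G\subset X$ open and $w\ge0$, let $H^*(G,w)$ be the cohomology of $\cP_{\max}\boxtimes\cP_{\min}$ on $G\times X$ with supports in $\{(x,y):d(x,y)\le w\}$. Part i) of the next lemma is where the duality of the two mezzoperversities enters.

\begin{lemma}\label{lem:Diagonal}
\begin{itemize}
\item[i)] $H^i(G,0)=0$ for $i<n$, and the Thom isomorphism over $X[n]$ induces $H^n(G,0)\cong H^0(G\cap X[n];\bbR)$.
\item[ii)] Given $\eps,w>0$ there is a $w'>0$ such that, for all $X\in\sX$ and all $F\subset X$ of diameter at most $10$, the image of $H^*(F^{2\eps},w')$ in $H^*(F^\eps,w)$ is contained in the image of $H^*(F^\eps,0)$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Let $\iota:S'\to X$ be a stratum of codimension $\ell>0$. By \eqref{eq:Axioms}, $\iota^!\cP$ has locally constant cohomology, in degrees at least $\bar p(\ell)+2$. Since $\bar p_{\max}(\ell)+\bar p_{\min}(\ell)=\ell-2$, the K\"unneth formula in a product of charts shows that the local cohomology of $\cP_{\max}\boxtimes\cP_{\min}$ along $S'\times S'$ lies in degrees at least $\ell+2$. The diagonal of $S'$ has codimension $n-\ell$ in $S'\times S'$, so the local cohomology along it lies in degrees at least $n+2$. Removing these diagonals one at a time therefore does not change $H^i(G,0)$ for $i\le n$. What remains is the Thom isomorphism for the diagonal of a manifold.

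ii) First fix $X$ and open sets $G'\Subset G$. Exhaust $G$ by $G'=G_1\Subset G_2\Subset\cdots$, and let $w=w_1>w_2>\cdots$ tend to zero. By excision and Wilder's principle, the maps of the inverse system $H^*(G_j,w_j)$ have finite rank. So for large $j$ the image of $H^*(G_j,w_j)$ in $H^*(G',w)$ equals the image of the inverse limit, onto which $H^*(G,0)$ maps. Thus the image of $H^*(G,w_j)$ in $H^*(G',w)$ is that of $H^*(G,0)$.

If no uniform $w'$ existed, a sequence of counterexamples $(X_m,F_m)$ with $w'=1/m$ would subconverge to some $(Z,F)$. Apply the preceding paragraph in $Z$ to $G=F^{7\eps/4}$, $G'=F^{5\eps/4}$ and $w/2$, and transport the conclusion by the stability maps. This is a contradiction.
\end{proof}

\subsection{Kernels at one scale}
Let $G\subset X$ be open, at distance at least $3$ from $\Sigma_{k-1}$. A \textbf{kernel cochain} $t$ over $G$, of complexity at most $N\ge1$, is defined on the tuples of points $(x_0,y_0),\dots,(x_i,y_i)$ of $G\times X$ that have diameter less than $1/N$. Its value on such a tuple is a sum of at most $N$ products $u\otimes u'$, where
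\[
u\in\cL_{\max}(B(x_0,1/N)),\qquad u'\in\cL_{\min}(B(y_0,1/N))
\]
are controlled of complexity at most $N$. It has \textbf{width} $w\le1$ if it vanishes when $d(x_0,y_0)>w$. The differential $D$ is defined as before, after increasing $N$. Equations between cochains are required to hold after increasing $N$, and a bound on complexity is understood to include this value of $N$.

For a sufficiently fine partition of unity $(\varphi_a)$ indexed by points of $X$, formula \eqref{eq:Real} with the partition $\varphi_a(x)\varphi_b(y)$ turns $t$ into a form $\cR t$. It is a locally finite sum of products
\begin{equation}\label{eq:Products}
\alpha(x)\wedge\beta(y),\qquad \alpha\in\cL_{\max},\quad \beta\in\cL_{\min}\text{ of compact support.}
\end{equation}
If $t$ is a cocycle of total degree $n$, its \textbf{mass} is the function $x\mapsto\int_y\cR t$. By \eqref{eq:Stokes} and (A1) it is locally constant on $G$. By \eqref{eq:Stokes} and \eqref{eq:Prism} it is independent of the partition and vanishes on coboundaries.

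\begin{lemma}\label{lem:Kernels}
Given $0<\eps<\eps'\le1$ and $0<w\le1$, there is a $w'>0$ such that the following hold, uniformly in $X\in\sX$ and in all $F\subset X$ with $\dist(F^{\eps'},\Sigma_{k-1})\ge3$.
\begin{itemize}
\item[i)] Over $F^\eps$ there is a cocycle of degree $n$, width $w$, mass $1$ and bounded complexity.
\item[ii)] Let $t$ be a cocycle over $F^{\eps'}$ of width $w'$, either of degree less than $n$, or of degree $n$ and mass $0$. Then $t=De$ over $F^\eps$, where $e$ has width $w$ and complexity bounded in terms of that of $t$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Sets of diameter at most $4$.} Consider a convergent sequence $(X_m,F_m)\to(Z,F)$. Germs of sequences of kernel cochains of bounded complexity form a complex of sheaves $\cK$ on $Z[k]\times Z[k]$. Cochains can be multiplied by the indicator function of any set of initial points $(x_0,y_0)$. Hence $\cK$ is soft, and sections and equations over a compact set are represented with bounded complexity.

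The augmentation $\cC_{\max}\boxtimes_\bbB\cC_{\min}\to\cK$ is a quasi-isomorphism. Indeed, on a neighborhood of diameter much less than $1/N$, inserting its center as first vertex contracts the \v Cech direction. What is left are the germs of sequences of tensors of bounded rank and complexity, and these form the tensor product of the two stalks over $\bbB$. To see that there are no further relations, note that finitely many sequences $u_j$ span a torsion-free, hence free, $\bbB$-module, and that a basis of it is linearly independent for almost all $m$. Torsion-free $\bbB$-modules are flat, so Proposition \ref{prop:Model} gives
\begin{equation}\label{eq:Kunneth}
\cK\cong(\cP_{\max}\boxtimes\cP_{\min})\otimes\bbB .
\end{equation}

Cohomology of compact pairs commutes with $\otimes\bbB$, and $\cK$ is soft. So, up to an arbitrarily small shrinking of $G$ and increase of $w$, the group $H^*(G,w)\otimes\bbB$ is computed by sequences of cochains over $\theta_mG$ of width $w$ and bounded complexity.

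With the appropriate sign for the Thom class, an element $\xi\in H^n(G,0)\otimes\bbB$ is represented by cocycles of mass $\xi$. Since mass is locally constant, it is enough to check this near a manifold point of $Z$, with very small width. There we may use $\xi$ times an Alexander--Spanier Thom cocycle with constant coefficients, and a partition that is trivial in $x$. The integral over $y$ depends only on the class in $H^n_c(\bbR^n;\ori)$. It can therefore be computed in a bi-Lipschitz chart of $X_m^*$, where it equals $\xi$ by de Rham's theorem.

Choose $w'$ by Lemma \ref{lem:Diagonal} ii), leaving room for the small changes of radii and widths above. By that lemma, a sequence of cocycles as in ii) has, on a neighborhood of the closure of $F^\eps$ and with width $w/2$, a class supported on the diagonal. By part i) of that lemma and the computation of the mass, this class is zero. So the sequence has primitives of bounded complexity for almost all $m$. Likewise the class $\xi=1$ gives cocycles as in i). Applying this to a sequence of would-be counterexamples, the $m$-th of which admits no solution of complexity at most $m$, proves both statements.

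\emph{Arbitrary sets.} The lemma follows at once for unions of sets of diameter at most $4$ at mutual distance at least $5$. Call a set \emph{sparse} if it is a union of pieces of diameter at most $2$ at mutual distance at least $10$. By volume comparison, any $F$ is a union of a bounded number of sparse sets. By induction we may assume that $F=F_1\cup F_2$, where the lemma is known for $F_1$ and $F_2$ is sparse.

Choose $\eps<\eps_1<\eps_2<\eps'$. Solve problem i) or ii) over $F_1^{\eps_2}$ and over $F_2^{\eps_2}$, by cochains $e_1$ and $e_2$ of sufficiently small width. Their difference is a cocycle of the kind considered in ii), over the $(\eps_2-\eps_1)$-neighborhood of $I=F_1^{\eps_1}\cap F_2^{\eps_1}$. The set $I$ is a union of well separated pieces of diameter at most $4$, so $e_1-e_2=Df$ over $I$. Extend $f$ by zero. Then $e_1$ and $e_2+Df$ agree over $I$, and they patch to a solution over $F^\eps$. The widths are chosen backwards through these finitely many steps, and do not depend on the complexities.
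\end{proof}

\subsection{Summation over scales}

\begin{proposition}\label{prop:Parametrix}
Let $X\in\sX$ and $F=\{\dist(\cdot,\Sigma_{k-1})>4\}$. For $r=2^{-j}\le1$ there are operators $P_r,K_r:L^2(X)\to L^2(F)$, of degrees $0$ and $-1$, which move supports by at most $2r$ and satisfy $\norm{P_r}\le C$ and $\norm{K_r}\le Cr$. They have the following properties.
\begin{itemize}
\item[i)] For $u\in\cD_{\max}(d)$ we have on $F$
\begin{equation}\label{eq:Homotopy}
u=P_ru+dK_ru+K_rdu,\qquad dP_ru=P_rdu .
\end{equation}
Up to signs, the transposed operators satisfy the same identities in $\cD_{\min}(d)$, for elements with compact support in $F$.
\item[ii)] As $r\to0$, $P_ru\to u|_F$ weakly for all $u\in L^2$.
\item[iii)] Over any ball of radius $r$, the kernel of $P_r$ is a sum of at most $C$ products \eqref{eq:Products}.
\item[iv)] Given $x$ with $B(x,1)\subset F$, we can arrange that $P_1$ and its transpose send forms of norm at most $1$ to forms which are controlled on $B(x,1/C)$, with complexity at most $C$.
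\end{itemize}
\end{proposition}

\begin{proof}
Let $w'$ be given by Lemma \ref{lem:Kernels} for $(\eps,\eps',w)=(\frac18,\frac14,1)$. In $r^{-1}X$ choose a cocycle $t_r$ over $F^{1/2}$ of degree $n$, mass $1$, width $w'$ and bounded complexity. In the same units, $t_r-t_{r/2}$ is a cocycle over $F^{1/4}$ of mass $0$, width $w'$ and bounded complexity. So it equals $De_r$ over $F^{1/8}$.

Choose partitions of unity on $r^{-1}X$ subordinate to balls of a fixed small radius, with bounded overlap and bounded Lipschitz constants, and put $\kappa_r=\cR t_r$. Using \eqref{eq:Prism} to change partitions, we obtain forms $\eta_r$ with
\[
d\kappa_r=0,\qquad \kappa_r-\kappa_{r/2}=d\eta_r\qquad\text{on }F\times X.
\]
In the metric of $r^{-1}X$, both $\kappa_r$ and $\eta_r$ are supported within distance $2$ of the diagonal. Over each unit ball they are sums of boundedly many products \eqref{eq:Products} of bounded $L^2$ norm.

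Let $P_r$ and $H_r$ be the integral operators with these kernels, with the signs for which the current of the diagonal gives the identity. They are uniformly bounded in $r^{-1}X$. Since $H_r$ lowers degrees by one, in the original metric we have $\norm{P_r}\le C$ and $\norm{H_r}\le Cr$. By \eqref{eq:Stokes},
\begin{equation}\label{eq:Step}
dP_r=P_rd,\qquad P_r-P_{r/2}=dH_r+H_rd\qquad\text{on }\cD_{\max}(d).
\end{equation}
The transposes send compactly supported forms to finite combinations of the $\beta$'s, so they satisfy the corresponding identities in $\cD_{\min}(d)$. Property iii) is clear.

For ii), the uniform bounds and the shrinking supports allow us to test on forms $\phi$, $u$ of complementary degrees that are smooth and compactly supported in one bi-Lipschitz chart of $F\cap X^*$. The linear homotopy from $y$ to $x$ gives
\[
\phi(x)\wedge u(y)=(\phi\wedge u)(x)+d\Psi+\Psi',\qquad |\Psi'|\le C|x-y|,
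\]
with all terms compactly supported in $x$. Pair this with $\kappa_r$. The first term gives $\int\phi\wedge u$, because the mass is $1$. The second gives zero, because $\kappa_r$ is closed. The third gives $O(r)$, because the $L^1$ norm of $\kappa_r$ over each ball of radius $r$ is $O(r^n)$. This proves ii).

Now put $K_r=-\sum_{j\ge0}H_{2^{-j}r}$. The series converges in norm, and $\norm{K_r}\le Cr$. Sum \eqref{eq:Step} and pass to the limit, using ii) and the fact that the graph of a closed operator is weakly closed. This gives i), for both domains.

For iv), choose the partition at scale $r=1$ so that the function indexed by $x$ equals $1$ on $B(x,1/C)$. Over this ball no factor $d\varphi_a$ in the first variable occurs in \eqref{eq:Real}. The forms $\alpha$ in \eqref{eq:Products} are then the controlled forms that appear in $t_1$, and $P_1u$ is a combination of boundedly many of them with bounded coefficients. The same argument applies in the second variable.
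\end{proof}

\section{$L^2$ cohomology and the spectrum}

\subsection{Completion of the induction}

\begin{proof}[Proof of Theorem \ref{thm:Local}]
Assume the theorem for $k+1$ if $k<n$. By Proposition \ref{prop:Model}, it is enough to show that $\cH^*(\cC)_z\to\cH^*(\cA)_z$ is bijective for $z\in S$.

For $k=n$, injectivity is clear. For $k<n$ it holds because the injective map $\cH^*(\cC)_z\to V\otimes\bbB$ factors through $\cH^*(\cA)_z$.

For surjectivity, let $(\alpha_m)$ be a closed germ at $z$. After rescaling by a fixed factor, we may assume that the $\alpha_m$ are closed and bounded on $B(\theta_mz,20)$, and that this ball misses $\Sigma_{k-1}$. Multiply $\alpha_m$ by a Lipschitz cutoff which is supported in $B(\theta_mz,10)$ and equals $1$ on $B(\theta_mz,5)$. In the maximal case, \eqref{eq:Homotopy} and the bound on supports give
\[
\alpha_m=P_1\alpha_m+dK_1\alpha_m\qquad\text{on }B(\theta_mz,1).
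\]
Here $(K_1\alpha_m)$ is a germ of $\cA$, and by Proposition \ref{prop:Parametrix} iv), $(P_1\alpha_m)$ is a closed germ of $\cC$. In the minimal case we use the transposes.
\end{proof}

\subsection{The Hodge theorem and the uniform gap}
Lemma \ref{lem:Uniform} and Proposition \ref{prop:Parametrix} are now available for $k=0$, where $F=X$.

\begin{proof}[Proof of Theorem \ref{thm:Hodge}]
Rescale so that $X\in\sX$ for some $v$. By Lemma \ref{lem:Uniform}, $\cL_{\max}\cong\cP_{\max}$. Since $\cL_{\max}$ is soft and its global sections are $\cD_{\max}(d)$, the $L^2$ cohomology is $IH^*_{\bar n}(X)$.

Let $u$ lie in the spectral subspace of $\Delta$ for $[0,\lambda]$, and suppose $P_ru=0$. By \eqref{eq:Homotopy},
\[
\norm u^2=\langle K_ru,d^*u\rangle+\langle K_rdu,u\rangle\le 2Cr\sqrt\lambda\,\norm u^2 .
\]
So $P_r$ is injective on this subspace as soon as $2Cr\sqrt\lambda<1$. By Proposition \ref{prop:Parametrix} iii), the rank of $P_r$ is $O(r^{-n})$. The dimension $N(\lambda)$ of the spectral subspace therefore satisfies
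\begin{equation}\label{eq:Count}
N(\lambda)\le C(1+\lambda)^{n/2},
\end{equation}
where $C$ depends only on $n$, $v$ and a bound for the diameter. Hence $\Delta$ has compact resolvent. The Kodaira decomposition and the identification of $\ker\Delta$ with $L^2$ cohomology follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Gap}]
We first show that the positive spectrum is uniformly bounded away from zero. If not, there is a convergent sequence $X_m\to Z$ of spaces as in the theorem, with positive eigenvalues $\lambda_m\to0$. Every positive eigenvalue has an exact eigenform, in some degree. Let $\alpha_m$ be one of norm $1$. Each primitive of $\alpha_m$ has norm at least $\lambda_m^{-1/2}$. But $Z$ is compact and the stability maps are homeomorphisms, so Lemma \ref{lem:Uniform} iii), with $T=Z$, provides bounded primitives. This is a contradiction.

Given this gap, \eqref{eq:Count} yields $j\le N(\lambda_{j,p})\le C'\lambda_{j,p}^{n/2}$.
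\end{proof}

\section{Witt spaces and Poincar\'e duality}

\begin{proof}[Proof of Theorem \ref{thm:Stokes}]
Trivialize $\ori$. By \eqref{eq:Axioms} and induction over the strata, the natural morphism $\cP_{\min}\to\cP_{\max}$ is an isomorphism exactly when $X$ is Witt. If the two domains coincide, then $\cL_{\min}=\cL_{\max}$, so $X$ is Witt by Lemma \ref{lem:Uniform}.

Conversely, the Witt spaces in $\sX$ with orientable top stratum form a class which is closed under rescaling and, by stability, under limits. On this class $\cC_{\min}\cong\cP_{\max}\otimes\bbB$. So \eqref{eq:Kunneth} remains true if we require the first factors of our kernel cochains also to be controlled sections of $\cL_{\min}$. Lemma \ref{lem:Kernels} and Proposition \ref{prop:Parametrix}, for $k=0$, then hold on this class with the same proofs, and now $P_r$ takes values in $\cD_{\min}(d)$.

If $u\in\cD_{\max}(d)$, then $P_ru\to u$ and $dP_ru=P_rdu\to du$ weakly. The graph of the minimal extension is weakly closed, so $u\in\cD_{\min}(d)$. Finally, when the two domains agree, the Hodge star interchanges the domains of $d$ and $d^*$. It therefore maps $\ker\Delta_p$ isomorphically onto $\ker\Delta_{n-p}$.
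\end{proof}

\end{document}
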